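\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\SL{\mathrm{SL}_2}
\def\SU{\mathrm{SU}_2}
\def\Orb{{\mathcal O}}
\def\Res{\operatorname{Res}}
\def\sep{\beta_{\mathrm{sep}}}

\begin{document}
\title[Degree bounds for binary forms]{Clustering properties and linear degree bounds for the invariants of binary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Dixmier predicts that the invariants of binary forms of degree $n$ have a system of parameters whose degrees grow linearly with $n$. We prove that such a system exists: its degrees are those proposed by Dixmier, after a shift of size $O(n)$. We also prove that the invariants of degree $O(n)$ separate the closed orbits, and in particular define the nullcone. This order of growth is optimal. As a consequence, Jordan's bound $n^6$ for the degrees of the generators is replaced by $O(n^2)$ for one form and by $O(n^4)$ for any system of forms. The proofs combine interpolation polynomials with factorization formulas on clusters of roots, the latter starting from the clustering property of rectangular Jack polynomials.
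\end{abstract}

\maketitle

\section{Introduction}

Let $V_n$ be the space of complex binary forms of degree $n$ and let $R=\C[V_n]^{\SL}$ be its algebra of invariants. The elements of $R$ are coordinates on the moduli space of $n$ unordered points of the projective line. Written in terms of the roots, an invariant of degree $L$ is a translation invariant symmetric polynomial, of degree at most $L$ in each variable and homogeneous of degree $nL/2$. The same polynomials occur in the theory of the quantum Hall effect, as the rotation invariant states of $n$ bosons on a sphere \cite{BH}.

Gordan showed in 1868 that $R$ is finitely generated. How large the degrees have to be is much less understood. For a representation $V$ of $\SL$, the question is measured by three numbers
\[
\sigma(V)\leq\sep(V)\leq\beta(V).
\]
They are the least $d$ such that the homogeneous invariants of degrees $1,\dots,d$, respectively, define the nullcone, separate the closed orbits, and generate all the invariants. Jordan \cite{Jor1,Jor2} proved that $\beta(V)\leq n^6$ for any system of forms of degrees at most $n$, where $n\geq2$. Hilbert \cite{Hil} described the nullcone and related it to finite generation. His method was made effective by Popov \cite{Pop}, with systems of parameters of exponentially large degrees, and by Derksen \cite{Der}, whose general estimates give $\sigma(V_n)=O(n^3)$ and $\beta(V_n)=O(n^7)$; see also \cite[Section 4.7]{DK}. To our knowledge, the exponents $3$ for $\sigma$ and $6$ for $\beta$ are the best ones in the literature.

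Far smaller degrees are expected. Dixmier \cite{Dix} conjectured in 1985 that $R$ has a homogeneous system of parameters of degrees
\begin{equation}\label{Dixmier}
\begin{array}{ll}
4,6,8,\dots,2n-2&\mbox{for $n$ odd, $n\geq15$,}\\
2,4,5,6,6,7,\dots,n-1&\mbox{for $n\equiv2\pmod4$, $n\geq18$,}\\
2,3,4,\dots,n-1&\mbox{for $n\equiv0\pmod4$.}
\end{array}
\end{equation}
Brouwer, Draisma and Popoviciu \cite{BDP} studied the divisibility conditions that such degrees must satisfy, and determined the possible degrees for small $n$. Abdesselam \cite{Abd} proved the algebraic independence of a family of invariants related to the conjecture.

This paper settles the order of growth that (\ref{Dixmier}) predicts. We prove that
\[
n-1\leq\sigma(V_n)\leq\sep(V_n)\leq Cn
\]
with an absolute constant $C$ (Theorem \ref{separate}). The lists (\ref{Dixmier}) are obtained from $2,\dots,n-1$ by doubling some of the entries. We prove that the same rule applied to $M+2,\dots,M+n-1$ gives the degrees of a system of parameters, for every multiple $M\geq Cn$ of $2(n-1)$ (Theorem \ref{hsop}). We deduce that $\beta(V_n)=O(n^2)$, and that the exponent $6$ in Jordan's theorem on systems of forms can be replaced by $4$ (Corollary \ref{generators}). We do not prove the conjecture in its exact form, which is the case $M=0$, and our constant $C$ is large.

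The approach has a parallel in the work of Dunkl and Luque \cite{DL} on rectangular Macdonald polynomials. Instead of expanding a homogeneous polynomial, they identify it with a nonhomogeneous one defined by its zeros on a finite set. They deduce that it is a highest weight vector, and that it reduces to a product when several variables form a cluster. Our difficulty is similar: it is easy to write down invariants, but hard to show that a sum with many terms is nonzero at a given form. Our argument has two parts, and the second uses special cases of their clustering formula. When no root has multiplicity close to $n/2$, we use nonhomogeneous polynomials which vanish at all points but one of a finite section of the orbit. They provide so many functions on the orbit that some product has a nonzero average. When a root has multiplicity close to $n/2$, this argument degenerates. In that case we start from the rectangular Jack polynomials and build invariants which reduce to a product on the cluster.

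We begin with the classical vocabulary of semi-invariants and with the meaning of the rectangular Jack polynomials for binary forms. Next come the equations of an orbit, its interpolation polynomials and the resulting invariants. The clustering formulas follow, first for one cluster and then for two. These ingredients are then assembled into the proofs of the main results, and we end with the questions that remain open.

\section{Binary forms}

We refer to \cite{GY,Olv} for the classical facts of this section. Unless otherwise stated $n\geq5$; for $n\leq4$ the algebra $R$ is generated in degrees at most $4$.

\subsection{Semi-invariants and covariants}
We write a form as
\[
F=\sum_{i=0}^n\binom ni a_iu^{n-i}v^i,
\]
call $a_0,\dots,a_n$ its coefficients, and give $a_i$ the weight $i$. A \emph{root} of $F$ is a linear factor, up to a scalar. The Lie algebra of $\SL$ acts on $\C[V_n]$ through the derivations
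\[
\Omega=\sum_i i\,a_{i-1}\frac{\partial}{\partial a_i},\qquad
D=\sum_i(n-i)\,a_{i+1}\frac{\partial}{\partial a_i}.
\]
A \emph{semi-invariant} is a polynomial killed by $\Omega$ and homogeneous for both degree and weight. A semi-invariant $\phi$ of degree $d$ and weight $w$ is the leading coefficient of a unique covariant $C_\phi:V_n\to V_{nd-2w}$. It vanishes on the orbit of $F$ if and only if $C_\phi(F)=0$. We denote by $R_L$ the space of invariants of degree $L$.

The transvectant $(A,B)_r$ of two forms with coefficients $A_i$ and $B_i$ is the bilinear covariant with leading coefficient
\begin{equation}\label{transvectant}
\sum_{i=0}^r(-1)^i\binom ri A_iB_{r-i}.
\end{equation}
The transvectants are the components of $A\otimes B$ in the Clebsch--Gordan decomposition. For linear forms we write $[\ell,\ell']=(\ell,\ell')_1$.

The \emph{protomorphs} $\pi_2,\dots,\pi_n$ are defined as follows: $\pi_{2k}$ is the leading coefficient of $(F,F)_{2k}$, and $\pi_{2k+1}$ is that of $(F,(F,F)_{2k})_1$. The semi-invariant $\pi_j$ has weight $j$ and degree at most $3$, and
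\begin{equation}\label{proto}
\pi_{2k}=2a_0a_{2k}+\cdots,\qquad \pi_{2k+1}=a_0^2a_{2k+1}+\cdots,
\end{equation}
where the omitted terms involve only coefficients of smaller index.

\subsection{Rectangular Jack polynomials}
The factorization in the next statement is the Jack limit of the main theorem of \cite{DL}. For the highest weight property, see also \cite{BH,JL}.

\begin{theorem}[Dunkl--Luque]\label{DL}
Let $m\geq2$ and $1\leq k\leq n/2$, with $\gcd(n-k+1,m-1)=1$. For $\alpha=-\frac{n-k+1}{m-1}$, the Jack polynomial $P^{(\alpha)}_{m^k}(x_1,\dots,x_n)$ is killed by $\sum_i\partial/\partial x_i$, and
\[
P^{(\alpha)}_{m^k}(x_1,\dots,x_k,y,\dots,y)=\prod_{i=1}^k(x_i-y)^m.
\]
\end{theorem}

We need the cases $m=2$ and $m=3$. In the language of binary forms they give the following classical properties.

\begin{corollary}\label{rect}
Let $0\leq k\leq n/2$ and $F\in V_n$.
\begin{enumerate}
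\item If $F$ has a root of multiplicity greater than $n-k$, then $(F,F)_{2k}=0$.
\item If $\ell$ is a root of multiplicity exactly $n-k$, then $(F,F)_{2k}$ is a nonzero multiple of $\ell^{2n-4k}$.
\item If $4$ divides $n$, some invariant of degree $3$ is nonzero at $(uv)^{n/2}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The case $k=0$ is clear. Write $F(u,1)=a_0\prod_i(u-x_i)$. The Jack polynomial has degree $m$ in each variable, so $\phi=a_0^mP^{(\alpha)}_{m^k}(x)$ is a semi-invariant of degree $m$ and weight $mk$. By Theorem \ref{DL} and continuity, $\phi$ vanishes when $n-k+1$ roots coincide. Taking $y=0$, we see that $\phi=\pm\binom nk^ma_k^m$ on the forms divisible by $u^{n-k}$.

For $m=2$, the Clebsch--Gordan rule shows that $C_\phi$ is a nonzero multiple of $(F,F)_{2k}$. This proves (1) and the nonvanishing in (2). If $\ell=u$, all the monomials of $F$ have weight at least $n-2k$ for the diagonal torus. Those of $(F,F)_{2k}$ then have weight at least $2n-4k$, which leaves only $u^{2n-4k}$. For (3), take $m=3$ and $k=n/2$.
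\end{proof}

\subsection{Closed orbits and their degrees}
For $F\neq0$, let $p(F)$ be the largest multiplicity of a root, and set
\[
s(F)=n-2p(F).
\]
We put $p(0)=\infty$. The nullcone consists of the forms with $p(F)>n/2$. The forms with $s(F)>0$ are called \emph{stable}. The closed orbits are those of the stable forms, of $0$ and, for even $n$, of the multiples of $(uv)^{n/2}$. They correspond bijectively to the points of $\operatorname{Spec}R$, which has dimension $n-2$ \cite{Hil,MFK}. We write $F\sim F'$ when $F$ and $F'$ lie in the same orbit.

The set
\[
\Gamma(F)=\{L\in\N:\ I(F)\neq0\mbox{ for some }I\in R_L\}
\]
is closed under addition. A stable form has at least three distinct roots, so the group $H_F=\{h\in\SL:hF\in\C F\}$ is finite. Define a character of $H_F$ by $hF=\chi(h)F$, and let $e(F)$ be its order. Then $e(F)$ divides every element of $\Gamma(F)$.

If $h\in H_F$ has order $k\geq2$ modulo $\pm1$, it fixes at most two roots and permutes the others in cycles of length $k$. Hence $k\leq n$, and therefore
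\begin{equation}\label{ebound}
e(F)\leq2n.
\end{equation}

\begin{example}\label{lower}
The form $F=u^n+uv^{n-1}$ is stable, and its monomials have weights $n$ and $2-n$ for the diagonal torus. On their span, the degree of a monomial fixed by the torus is a multiple of $(2n-2)/\gcd(n,2)$. So $\sigma(V_n)\geq n-1$ for even $n$, and $\sigma(V_n)\geq2n-2$ for odd $n$.
\end{example}

\section{Interpolation on an orbit}

In this section $F$ is stable. We set $\Orb_F=\C^*\cdot\SL F$ and denote its closure by $X_F$. This is an irreducible cone of dimension $4$, and its ideal is stable under $D$.

\subsection{Equations of small degree}
For $4\leq k\leq n$, let $d_k$ be the least degree of a nonzero homogeneous polynomial in $a_0,\dots,a_k$ which vanishes on $X_F$. The sequence $(d_k)$ is nonincreasing.

\begin{lemma}\label{dk}
We have $d_4\leq3072\,n$ and $d_4+\cdots+d_n\leq20400\,n$.
\end{lemma}

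\begin{proof}
The operator $\Omega$ does not depend on $n$, so the semi-invariants in $a_0,\dots,a_k$ are those of $V_k$. The module $\C[V_k]_d$ has at least $\binom{d+k}k/(dk+1)$ irreducible summands. Each contains a semi-invariant, and at most $dk+1$ weights occur. So for some weight, the semi-invariants of degree $d$ in $a_0,\dots,a_k$ form a space of dimension at least $\binom{d+k}k/(dk+1)^2$. The equation $C_\phi(F)=0$ imposes at most $nd+1$ linear conditions on this space. Since $(dk+1)^2(nd+1)\leq8k^2d^3n$, we obtain
\[
\binom{d+k}k>8k^2d^3n\quad\Longrightarrow\quad d_k\leq d.
\]
The binomial coefficient is larger than $d^k/k!$ and larger than $k^d/d!$. Taking $k=4$ gives $d_4\leq3072n$, and taking $k=5$ gives $d_5\leq156\sqrt n$. Taking $d=4$ gives $d_k\leq4$ for $k\geq111\sqrt n$. The sum is therefore at most $(3072+111\cdot156+4)n$.
\end{proof}

An equation in $a_0,\dots,a_k$ can be viewed as a differential equation of order $k$ for $F$. For $k=4$ it corresponds to the signature curve of \cite[Chapter 8]{Olv}. As in differential algebra, we differentiate it. If $a_j$ is the last variable which occurs in a polynomial $f$, and $j<k\leq n$, then
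\begin{equation}\label{separant}
D^{k-j}f=(n-j)\cdots(n-k+1)\,\frac{\partial f}{\partial a_j}\,a_k+(\mbox{a polynomial in }a_0,\dots,a_{k-1}).
\end{equation}

\begin{lemma}\label{triangular}
The following assertions hold.
\begin{enumerate}
\item For $4\leq k\leq n$, there is a homogeneous $f_k\in\C[a_0,\dots,a_k]$ of degree $d_k$ which vanishes on $X_F$, whereas $\partial f_k/\partial a_k$ does not vanish identically on $X_F$.
\item The functions $a_0,\dots,a_3$ are algebraically independent on $X_F$.
\item Let $F'\notin\Orb_F$ have a closed orbit. Some homogeneous polynomial of degree at most $3072n$ vanishes on the orbit of $F'$ and does not vanish identically on $X_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an equation $f$ of degree $d_k$ in $a_0,\dots,a_k$, and let $a_j$ be its last variable. By minimality of the degree, $\partial f/\partial a_j$ is not zero on $X_F$. By (\ref{separant}), the polynomial $f_k=D^{k-j}f$ satisfies (1).

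If (2) failed, the same construction would also give a polynomial $f_3$. The Jacobian matrix of $f_3,\dots,f_n$ with respect to $a_3,\dots,a_n$ would be triangular and invertible at a general point of $X_F$. This would force $\dim X_F\leq3$.

For (3), the case $F'=0$ is clear. If $F'$ is a multiple of $(uv)^{n/2}$, its covariants are fixed by the diagonal torus, so they are multiples of powers of $uv$. Hence $(F',(F',F')_2)_1=0$, and $\pi_3$ is suitable by (2).

Finally suppose that $F'$ is stable. Let $f$ be an equation of least degree for $X_{F'}$ in $a_0,\dots,a_4$. It is irreducible, it involves $a_4$ by (2), and its degree is at most $3072n$. Assume that it vanishes on $X_F$. By (2), the projections of $\Orb_F$ and $\Orb_{F'}$ to $\C^5$ both contain a dense open subset of the hypersurface $f=0$. So they share a point at which $\partial f/\partial a_4\neq0$. By (\ref{separant}), the equations $D^if=0$ determine $a_5,\dots,a_n$ above this point. Thus $\Orb_F$ meets $\Orb_{F'}$, which is a contradiction.
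\end{proof}

\subsection{Interpolation polynomials}
Let $A_L$ be the component of degree $L$ of $\C[X_F]$. Fix a norm on $V_n$. Let $B_L$ be the space of regular functions $f$ on $\Orb_F$ which are homogeneous of degree $L$ and for which $|f(x)|/\|x\|^L$ is bounded. Clearly $A_L\subseteq B_L$. Set
\[
m=\sum_{k=4}^n(d_k-1).
\]
The next proposition shows that $A_L$ fills most of $B_L$ as soon as $L$ is large compared with $m$. The first inequality is a special case of an estimate of Chardin and Philippon \cite{CP}, and the second is a variant of one of Chardin \cite{Cha}. We include the short proofs.

\begin{proposition}\label{hilbert}
There is an integer $\delta\geq1$ such that, for all $L\geq m$,
\[
\dim A_L\geq\delta\binom{L-m+3}3\qquad\mbox{and}\qquad\dim B_L\leq\delta\binom{L+3}3.
\]
\end{proposition}

\begin{proof}
Choose linear forms $y_0,\dots,y_3$ such that $y:X_F\to\C^4$ is finite, and let $\delta$ be the degree of this map. Above a dense open subset of $\C^4$, it is an unramified covering whose fibres lie in $\Orb_F$ and avoid the zeros of $\prod_k\partial f_k/\partial a_k$. After a linear change of coordinates, this subset contains $o=(1,0,0,0)$. Let $\Xi$ be the fibre above $o$. It consists of $\delta$ points of the affine space $\Lambda=\{x\in V_n:y(x)=o\}$. Complete $y$ to a system of linear coordinates on $V_n$ by $z_4,\dots,z_n$. These are coordinates on $\Lambda$.

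Let $\xi\in\Xi$. The differentials of the $f_k$ are independent at $\xi$, so they cut out the tangent space of $X_F$, on which $y$ is injective. Hence $\xi$ is a simple zero of the system $f_4=\cdots=f_n=0$ on $\Lambda$. On $\Lambda$, write
\[
f_k=\sum_{l=4}^nf_{kl}\cdot(z_l-z_l(\xi)),\qquad \deg f_{kl}\leq d_k-1,
\]
and consider Kronecker's determinant $M_\xi=\det(f_{kl})$. It is a nonhomogeneous polynomial of degree at most $m$. Its value at $\xi$ is the Jacobian determinant, which is nonzero. At any other point $\eta$ of $\Xi$, the matrix $(f_{kl})$ kills the vector $z(\eta)-z(\xi)$. So
\begin{equation}\label{vanish}
M_\xi(\xi)\neq0,\qquad M_\xi(\eta)=0\quad\mbox{for }\eta\in\Xi\setminus\{\xi\}.
\end{equation}
Use $y_0$ to make $M_\xi$ homogeneous of degree $m$. By (\ref{vanish}), the matrix of the values of these $\delta$ polynomials is invertible on every fibre close to $\Xi$. They are therefore linearly independent over $\C[y_0,\dots,y_3]$ in $\C[X_F]$. This gives the first inequality.

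Now let $f\in B_L$. The product of the values of $f$ on a general fibre is a rational function $\mathrm N f$ on $\C^4$, homogeneous of degree $\delta L$. The map $y$ vanishes on $X_F$ only at $0$, so $\|x\|/\|y(x)\|$ is bounded there. It follows that $\mathrm Nf$ is locally bounded, hence is a polynomial. Near each point of $\Xi$, the restriction of $f$ to $y_0=1$ is a holomorphic function of $y_1,y_2,y_3$. Suppose that all the Taylor coefficients of order at most $L$ vanish in these $\delta$ expansions. Then $\mathrm Nf(1,y_1,y_2,y_3)$ has degree at most $\delta L$ and vanishes to order at least $\delta(L+1)$. Thus $\mathrm Nf=0$, and $f=0$. There are $\delta\binom{L+3}3$ such coefficients, which gives the second inequality.
\end{proof}

\subsection{Invariants of stable forms}
We denote by $\|g\|$ the operator norm of $g\in\SL$, so that $\|g^{-1}\|=\|g\|\geq1$.

\begin{lemma}\label{growth}
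There is $c>0$, depending on $F$, such that $\|gF\|\geq c\|g\|^{s(F)}$ for all $g\in\SL$.
\end{lemma}

\begin{proof}
In this proof $c$ stands for various positive constants independent of $g$. Write $F=\ell_1\cdots\ell_n$. By compactness, $\|gF\|\geq c\prod_i\|g\ell_i\|$. Two distinct roots $\ell,\ell'$ form a basis of $V_1$, so $\max(\|g\ell\|,\|g\ell'\|)\geq c\|g\|$. Hence $\|g\ell\|\geq c\|g\|$ for all the roots except at most one. That root satisfies $\|g\ell\|\geq c\|g\|^{-1}$, and its multiplicity is at most $p(F)$.
\end{proof}

\begin{proposition}\label{stable}
Let $F$ be stable and set $\rho=n/s(F)$. Every multiple $L$ of $e(F)$ such that
\[
L\geq2\cdot10^7\rho^3n
\]
belongs to $\Gamma(F)$. Moreover, if $F'\notin\Orb_F$ has a closed orbit, there is $I\in R_L$ with $I(F)\neq0$ and $I(F')=0$.
\end{proposition}

\begin{proof}
Replacing $F$ by a translate, we may assume that $H_F\subset\SU$. Let $f$ be given by Lemma \ref{triangular}(3), or $f=1$ if no form $F'$ is given. By Lemma \ref{dk}, $m+\deg f\leq\kappa n$ with $\kappa=24000$. The hypothesis implies that $L>768\kappa\rho^3n$.

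Write $L=L_1+L_2$, where $L_1$ and $L_2$ are multiples of $e(F)$ and are at least $L/3$. Let $L_0$ be the largest multiple of $e(F)$ which does not exceed $L/(3\rho)$. By (\ref{ebound}),
\[
L_0-m\geq\frac L{3\rho}-(\kappa+2)n\geq\frac L{4\rho}.
\]
In any degree divisible by $e(F)$, evaluation at $gF$ identifies the homogeneous regular functions on $\Orb_F$ with $\C[\SL/H_F]$. In this way we regard $A_{L_i}$ and $B_{L_i}$, for $i=0,1,2$, as subspaces of $\C[\SL/H_F]$.

Let $E\subset\C[\SL/H_F]$ consist of the functions which are polynomials of degree at most $nL_0$ in the entries of $g$. It contains $A_{L_0}$, so Proposition \ref{hilbert} gives
\begin{equation}\label{dimE}
\dim E\geq\frac{\delta L^3}{384\rho^3}.
\end{equation}
For $i=1,2$ we have $nL_0\leq s(F)L_i$, so $E\subseteq B_{L_i}$ by Lemma \ref{growth}. Restriction to $\SU$ is injective on $E$, and its image is stable under complex conjugation. Hence the bilinear form
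\[
\langle\phi,\psi\rangle=\int_{\SU}\phi(g)\psi(g)\,dg
\]
is nondegenerate on $E$.

Set $W_1=fA_{L_1-\deg f}$ and $W_2=A_{L_2}$. Multiplication by $f$ is injective on $\C[X_F]$. By Proposition \ref{hilbert}, the codimension of $W_i$ in $B_{L_i}$ is at most
\[
\delta\binom{L_i+3}3-\delta\binom{L_i-\kappa n+3}3\leq\delta\kappa n\binom{L+2}2\leq\delta\kappa nL^2.
\]
By (\ref{dimE}), this is less than $\frac12\dim E$. So $W_1\cap E$ and $W_2\cap E$ both have dimension greater than $\frac12\dim E$, and they cannot be orthogonal. We obtain homogeneous polynomials $P_1$ and $P_2$ such that $fP_1P_2$ has degree $L$ and the invariant
\[
I(x)=\int_{\SU}(fP_1P_2)(gx)\,dg
\]
is nonzero at $F$. It vanishes at $F'$, because $f$ vanishes on the orbit of $F'$.
\end{proof}

The next example shows that the dependence on $\rho$ cannot be removed. Forms with a large cluster of roots thus need a different treatment.

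\begin{example}
Let $n=2p+1$ with $p\geq3$, and $F=v^p(u^{p+1}+uv^p+v^{p+1})$. Here $s(F)=1$, $H_F=\{\pm1\}$ and $e(F)=2$. The torus weights of the three monomials are $1$, $2-n$ and $-n$. Hence $\Gamma(F)\subseteq(n-1)\N+(n+1)\N$, which does not contain the even number $2(p^2-p-1)$.
\end{example}

\section{Clustering properties of invariants}

In this section we fix integers $p$ and $s$ such that
\[
n=2p+s,\qquad1\leq s<n/20,
\]
and we set $N=n-p=p+s$. A \emph{cluster} is a root of multiplicity $p$. A form with $p(F)=p$ has one or two clusters.

\subsection{Sums over factorizations}
The following construction is of the same kind as Sylvester's double sums. Let $n=n_1+\cdots+n_r$. Let $J(Q_1,\dots,Q_r)$ be an invariant of $V_{n_1}\oplus\cdots\oplus V_{n_r}$, homogeneous of degree $L-n+n_i$ in $Q_i$. For $F=\ell_1\cdots\ell_n$, put
\begin{equation}\label{Psi}
\Psi_J(F)=\sum J(Q_1,\dots,Q_r)\prod_{i<j}\Res(Q_i,Q_j).
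\end{equation}
The sum is over the ordered partitions of $\{1,\dots,n\}$ into blocks of sizes $n_1,\dots,n_r$, and $Q_i$ is the product of the $\ell_a$ in the $i$th block. The sum is symmetric in the $\ell_a$ and has degree $L$ in each of them, so $\Psi_J\in R_L$. Because of the resultants, \emph{a term vanishes unless all the copies of each root lie in one block}.

To produce $J$ we use the map $\C[V_p]_d\to\C[V_1]_{pd}$ which evaluates a polynomial at $\ell^p$. It is surjective and equivariant, so it has an equivariant linear section. We refer to the application of such a section as \emph{lifting}.

\subsection{One cluster}
We denote the coefficients of a form $G\in V_N$ by $b_0,\dots,b_N$.

\begin{proposition}\label{one}
Let $L\geq N$. Let $\phi$ be a semi-invariant of $V_N$, of degree $L-p$ and weight $sL/2$, which vanishes on the forms having a root of multiplicity at least $p$. Then there is $\Psi\in R_L$ such that
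\[
\Psi(v^pG)=b_0^p\,\phi(G)\qquad\mbox{for all }G\in V_N.
\]
\end{proposition}

\begin{proof}
The covariant $C_\phi$ takes its values in $V_r$, where $r=N(L-p)-sL=p(L-N)$. The invariant $(C_\phi(G),\ell^r)_r$ equals $\phi(G)$ for $\ell=v$. Lifting it with respect to $\ell$, we obtain an invariant $J(Q_1,G)$ of degrees $L-N$ and $L-p$. It satisfies $J(v^p,G)=\phi(G)$, and it vanishes whenever $C_\phi(G)=0$.

Evaluate (\ref{Psi}) at $v^pG$. The $p$ factors $v$ have to lie in one block. If this is the second block, then $Q_2$ has a root of multiplicity at least $p$, so $C_\phi(Q_2)=0$. The only remaining term is $J(v^p,G)\Res(v^p,G)=\pm b_0^p\phi(G)$.
\end{proof}

The rectangular polynomials supply semi-invariants with the required vanishing property. We must check that they have no other common zeros. Statements of this type go back to Gordan and Jordan (see \cite{GY}).

\begin{lemma}\label{detect}
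If all the roots of $G\in V_N$ have multiplicity less than $p$, then $(G,G)_{2k}\neq0$ for some $k>s$.
\end{lemma}

\begin{proof}
Set $r=2s+2$, and note that $N>10s\geq2r-1$. Suppose that the conclusion fails. Odd transvectants of $G$ with itself vanish, so $(G,G)_j=0$ for all $j\geq r$. Then every equivariant map from $V_N\otimes V_N$ to $V_{N-r}\otimes V_{N-r}$ kills $G\otimes G$. In particular,
\[
\sum_{i=0}^r(-1)^i\binom ri\,\partial_u^{r-i}\partial_v^iG\otimes\partial_u^i\partial_v^{r-i}G=0.
\]
Let $W\subseteq V_r$ be spanned by the derivatives of order $N-r$ of $G$. Differentiating the first factor, we get $g(\partial_v,-\partial_u)G=0$ for all $g\in W$.

If the elements of $W$ had no common root, two of them would be coprime. They would generate all the forms of degree at least $2r-1$, in particular those of degree $N$, and this would give $G=0$. So there is a common root. It is a root of $G$ of multiplicity $N-k$, with $k\leq r-1\leq N/2$. The hypothesis $N-k<p$ means that $k>s$. Corollary \ref{rect}(2) now gives $(G,G)_{2k}\neq0$, a contradiction.
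\end{proof}

\begin{proposition}\label{theta}
Let $G\in V_N$ have $b_0\neq0$ and only roots of multiplicity less than $p$. There is a semi-invariant $\theta$ of $V_N$, of weight $q$ with $1\leq q\leq n-2$, such that $\theta(G)\neq0$ and the following holds.

Let $t\geq1$, and let $\psi$ be a product of at most $3s$ protomorphs of $V_N$, of total weight $w$. Suppose that
\[
L=\frac{2(tq+w)}s
\]
is an integer and that $L\geq4n$. Then there are $\Psi\in R_L$ and $a\geq1$ such that
\[
\Psi(v^pG')=(b_0^a\,\theta^t\psi)(G')\qquad\mbox{for all }G'\in V_N.
\]
\end{proposition}

\begin{proof}
Take $k>s$ such that $T=(G,G)_{2k}$ is nonzero, and let $T_i$ be its first nonzero coefficient. Then $i\leq2N-4k$. Put $c=1$ if $i\leq N$, and $c=2$ otherwise. Let $\theta$ be the leading coefficient of the covariant
\[
G'\longmapsto\big((G',G')_{2k},\,G'^{\,c}\big)_i.
\]
By (\ref{transvectant}), $\theta(G)=\pm T_ib_0^c\neq0$. Since $p>N-k$, Corollary \ref{rect}(1) shows that $\theta$ vanishes on the forms having a root of multiplicity at least $p$. Its weight is $q=2k+i$, and
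\[
2s<q\leq2N-2k\leq n-s-2.
\]
Its degree is $3$ if $c=1$. If $c=2$ its degree is $4$, and then $q>N>10s$. In both cases $\deg\theta\leq3q/(2s)$. Therefore
\[
\deg(\theta^t\psi)\leq\tfrac34L+9s\leq L-p,
\]
because $p+9s\leq n\leq L/4$. Multiply $\theta^t\psi$ by the power of $b_0$ which makes its degree equal to $L-p$. The weight remains $tq+w=sL/2$, and Proposition \ref{one} applies.
\end{proof}

We say that $v^pG$ is \emph{normalized} if $b_0=1$ and $b_1=0$. Any form with a cluster is equivalent to a normalized one. Indeed, once the cluster has been moved to $v$, a substitution $u\mapsto u+cv$ cancels $b_1$. The substitution $(u,v)\mapsto(\tau u,\tau^{-1}v)$ then multiplies $b_i$ by $\tau^{s-2i}$, so we can make $b_0=1$. By (\ref{proto}), the protomorphs $\pi_2,\dots,\pi_N$ of $G$ are coordinates on the set of normalized forms.

\begin{corollary}\label{sepone}
Let $F$ have $p(F)=p$ and exactly one cluster, and let $p(F')\geq p$. If the invariants of degree at most $8n$ agree at $F$ and $F'$, then $F\sim F'$.
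\end{corollary}

\begin{proof}
We may assume that $F=v^pG$ is normalized and that $F'=v^pG'$. Take $\theta$ and $q$ as in Proposition \ref{theta}. Let $t$ be the least multiple of $s$ with $2tq/s\geq4n$, so that $2tq/s\leq6n$. Let $\psi$ be a product of at most $s$ protomorphs whose weight $w$ satisfies $s\mid2w$. The corresponding invariant has degree at most $6n+2N\leq8n$.

The invariant attached to $\psi=1$ is nonzero at $F$, hence at $F'$. So $b_0(G')\neq0$, and we may normalize $F'$ as well. Then $\theta(G')^t=\theta(G)^t\neq0$, and consequently $\psi(G')=\psi(G)$ for all the products $\psi$ above. The cyclic group $\{\tau:\tau^s=1\}$ acts on the normalized forms by $\pi_j\mapsto\tau^{-2j}\pi_j$. By Noether's bound, these products generate its invariants. So $F$ and $F'$ lie in one orbit of this group.
\end{proof}

\subsection{Two clusters}
A form with two clusters is equivalent to $(uv)^pG$, where $G\in V_s$ has coefficients $b_0,\dots,b_s$ and $b_0b_s\neq0$. The space $U=(uv)^pV_s$ is stable under the group $K$ generated by the diagonal torus and by $\omega:(u,v)\mapsto(v,-u)$. The polynomial $(b_0b_s)^2$ is an invariant of $K$.

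\begin{proposition}\label{two}
Every homogeneous $\Theta\in\C[U]^K$ which is divisible by $(b_0b_s)^p$ is the restriction of an invariant of $V_n$ of the same degree. This invariant can be chosen to vanish on the forms with $p(F)>p$.
\end{proposition}

\begin{proof}
Write $\Theta=(b_0b_s)^p\phi$, and set $d=\deg\phi$ and $L=2p+d$. The polynomial $\phi$ is fixed by the torus, so each of its monomials $b_{i_1}\cdots b_{i_d}$ has $i_1+\cdots+i_d=sd/2$. Up to a nonzero constant, $b_i$ is the value of $(G,\ell^i\ell'^{\,s-i})_s$ at $(\ell,\ell')=(u,v)$. So $\phi$ is the value at $(u,v)$ of an invariant of $(\ell,\ell',G)$, of degree $sd/2$ in each of $\ell$ and $\ell'$.

Multiply this invariant by $[\ell,\ell']^{p(L-N)-sd/2}$. The exponent equals $p(p-s)+d(p-s/2)$, which is positive. Now lift with respect to $\ell$ and $\ell'$. We obtain an invariant $J$ of $V_p\oplus V_p\oplus V_s$, of degrees $L-N$, $L-N$ and $L-2p$, with $J(u^p,v^p,G)=\phi(G)$.

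In (\ref{Psi}) no block has more than $p$ elements, so $\Psi_J$ vanishes when $p(F)>p$. At $F=(uv)^pG$, only the terms indexed by $(u^p,v^p,G)$ and $(v^p,u^p,G)$ can be nonzero. The first one is $\varepsilon\Theta(F)$, for a fixed sign $\varepsilon$. The summand is an invariant of degree $L$ in each of its three arguments. So the second term is its value at $(u^p,v^p,(-1)^p\omega G)$, which is $\varepsilon\Theta(\omega F)=\varepsilon\Theta(F)$. Thus $\Psi_J/(2\varepsilon)$ is suitable.
\end{proof}

\begin{corollary}\label{septwo}
Let $F$ have two clusters, and let $p(F')\geq p$. If the invariants of degree at most $8n$ agree at $F$ and $F'$, then $F\sim F'$.
\end{corollary}

\begin{proof}
Proposition \ref{two}, applied to $(b_0b_s)^{2p}$, shows that $p(F')=p$. If $F'$ has only one cluster, we use Corollary \ref{sepone} with the two forms exchanged. So we may assume that $F$ and $F'$ lie in $U$.

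A sequence of integers of $[-s,s]$ with sum zero can be ordered so that its partial sums lie in $[1-s,s]$: choose a negative term when the partial sum is positive, and a nonnegative term otherwise. If the sequence has more than $2s$ terms, it therefore has a nonempty proper subsequence with sum zero. So the invariants of the torus on $U$ are generated in degrees at most $2s$. By Noether's bound for the group of order $2$, the algebra $\C[U]^K$ is generated in degrees at most $4s$.

The product of such a generator with $(b_0b_s)^{2p}$ extends to an invariant of degree at most $4s+4p\leq8n$. It follows that all the elements of $\C[U]^K$ agree at $F$ and $F'$. This includes the restrictions of the elements of $R$. Both orbits are closed, so they coincide.
\end{proof}

\section{Proof of the linear bounds}

From now on $C=2\cdot10^{11}$. If $s(F)\geq n/20$, Proposition \ref{stable} applies to all the multiples of $e(F)$ which are at least $1.6\cdot10^{11}n$. By (\ref{ebound}), the first two of them are less than $Cn$.

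\subsection{Separating invariants}

\begin{theorem}\label{separate}
If two binary forms of degree $n$ agree on the invariants of degree at most $Cn$, they agree on all the invariants. Consequently
\[
n-1\leq\sigma(V_n)\leq\sep(V_n)\leq Cn.
\]
\end{theorem}

\begin{proof}
The lower bound is Example \ref{lower}. For the upper bound, we may assume that the two forms $F$ and $F'$ have closed orbits, that $p(F)\leq p(F')$, and that $F\neq0$. We show that $F\sim F'$.

Suppose that $s(F)\geq n/20$. By Proposition \ref{stable}, $F'\in\Orb_F$, say $F'\sim cF$. The same proposition gives $c^L=1$ for two consecutive multiples $L$ of $e(F)$. So $c^{e(F)}=1$, which means that $c$ is a value of $\chi$. Hence $cF\sim F$.

If $1\leq s(F)<n/20$, we apply Corollary \ref{sepone} or Corollary \ref{septwo}.

If $s(F)=0$, we may take $F=c(uv)^p$ and $F'=c'(uv)^p$, with $p=n/2$. Corollary \ref{rect}(2) gives $c^2=c'^2$. When $p$ is odd this suffices, since $\omega F=-F$. When $p$ is even, Corollary \ref{rect}(3) also gives $c^3=c'^3$.
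\end{proof}

\subsection{Systems of parameters}
Set $\varepsilon=2$ for odd $n$ and $\varepsilon=1$ for even $n$. For a multiple $M$ of $2(n-1)$, define
\[
L_j=\varepsilon(M+j),\qquad2\leq j\leq n-1,
\]
with one exception: $L_3=2(M+3)$ when $n\equiv2\pmod4$. For $M=0$ these are the lists (\ref{Dixmier}). Let $\nu(F)$ be the number of indices $j$ such that $L_j\in\Gamma(F)$. For a set $Z$ of forms, let $\dim_RZ$ be the dimension of the closure of its image in $\operatorname{Spec}R$. We use a standard criterion (compare \cite{BDP,Kem}).

\begin{lemma}\label{criterion}
Suppose that the nonzero closed orbits are covered by finitely many sets $Z$ such that $\dim_RZ\leq\nu(F)$ for all $F\in Z$. Then $R$ has a homogeneous system of parameters of degrees $L_2,\dots,L_{n-1}$.
\end{lemma}

\begin{proof}
Let $\mathcal R=\prod_jR_{L_j}$. Consider the pairs formed by a point $x\neq0$ of $\operatorname{Spec}R$ and a family $(I_j)\in\mathcal R$ vanishing at $x$. The points $x$ with a given value of $\nu$ form a constructible set of dimension at most $\nu$, and each of them imposes $\nu$ independent linear conditions on $\mathcal R$. So the pairs form a variety of dimension at most $\dim\mathcal R$. Its nonempty fibres over $\mathcal R$ are stable under the action of $\C^*$ defined by the grading, hence have positive dimension. A general family in $\mathcal R$ therefore vanishes only at $0$.
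\end{proof}

\begin{lemma}\label{symmetric}
Let $Z_e$ be the set of stable forms with $e(F)=e$. Then $\dim_RZ_e$ is at most the number of indices $j$ such that $e$ divides $L_j$.
\end{lemma}

\begin{proof}
If $e$ divides $\varepsilon$, this number is $n-2$ and there is nothing to prove. Otherwise, let $F\in Z_e$ and choose $h\in H_F$ such that $\chi(h)$ has order $e$. Then $h\neq\pm1$. After a conjugation, $h$ acts by $(u,v)\mapsto(\zeta u,\zeta^{-1}v)$, where $\zeta^2$ has order $k$ and $2\leq k\leq n$. The indices $i$ with $a_i\neq0$ lie in one class modulo $k$, and $\chi(h)=\zeta^{n-2i}$. In particular $e$ divides $\varepsilon k$.

There are finitely many choices for $k$ and for the class. If the class has $r+1$ elements in $[0,n]$, the corresponding stable forms have $\dim_R\leq r$, since their orbits under the torus are curves.

Among $M+2,\dots,M+n-1$ there are at least $\lfloor(n-1)/k\rfloor$ multiples of $k$. Indeed, if $k$ does not divide $n-1$ this is true of any $n-2$ consecutive integers, and otherwise $k$ divides $M$. So we are done when $r\leq(n-1)/k$.

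In the remaining case, $k$ divides $n$, the class is that of $0$, and $r=n/k$. Then $\chi(h)=\zeta^n=\pm1$. Since $e$ does not divide $\varepsilon$, the integer $n$ is even, $e=2$, and $k$ does not divide $n/2$. So $k$ is even. At least $n/2-1$ of the $L_j$ are even, which is enough if $k\geq4$. If $k=2$, then $n\equiv2\pmod4$, and $L_3$ provides one more even degree.
\end{proof}

\begin{theorem}\label{hsop}
For every multiple $M\geq Cn$ of $2(n-1)$, the algebra of invariants of binary forms of degree $n$ has a homogeneous system of parameters of degrees $L_2,\dots,L_{n-1}$.
\end{theorem}

\begin{proof}
We check the hypothesis of Lemma \ref{criterion} on four kinds of sets.

\smallskip\noindent
\emph{Forms with $s(F)\geq n/20$ and a given value of $e(F)$.} By Proposition \ref{stable}, $\nu(F)$ is the number of $j$ such that $e(F)$ divides $L_j$. We conclude with Lemma \ref{symmetric}.

\smallskip\noindent
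\emph{Forms with $s(F)=0$.} Here $\dim_R=1$. We have $2\in\Gamma(F)$ by Corollary \ref{rect}(2), and $L_2$ is even.

\smallskip\noindent
\emph{Forms with two clusters and a given $s$, where $1\leq s<n/20$.} Here $\dim_R\leq\dim U-1=s$. By Proposition \ref{two}, applied to the even powers of $b_0b_s$, every multiple of $4$ which is at least $4p$ lies in $\Gamma(F)$. Hence $\nu(F)\geq\lfloor(n-2)/4\rfloor\geq s$.

\smallskip\noindent
\emph{Forms with one cluster and a given $s$, where $1\leq s<n/20$.} We normalize $F=v^pG$ and also fix the set
\[
S=\{j\in[2,N]:\pi_j(G)\neq0\}.
\]
Then $\dim_R\leq|S|$, and we have to prove that $\nu(F)\geq|S|$. Take $\theta$ and $q$ as in Proposition \ref{theta}. Let $A$ be the image of $S\cup\{0\}$ in $\Z/q\Z$, and put $3A=A+A+A$.

We claim that $\varepsilon x\in\Gamma(F)$ for every integer $x\geq4n$ whose class lies in $3A$. Write $x=tq+j_1+j_2+j_3$ with $j_i\in S\cup\{0\}$. Then $t\geq1$, because $3N<4n$. The number $r=\varepsilon s/2$ is an integer, since $s$ and $n$ have the same parity. With the convention $\pi_0=1$, the product $(\theta^t\pi_{j_1}\pi_{j_2}\pi_{j_3})^r$ has weight $rx$ and is nonzero at $G$. Proposition \ref{theta} turns it into an invariant of degree $2rx/s=\varepsilon x$ which is nonzero at $F$. This proves the claim. So $\nu(F)$ is at least the number of $x\in[M+2,M+n-1]$ whose class lies in $3A$.

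Let $H$ be the group of translations which preserve $3A$. Kneser's theorem \cite[Chapter 4]{Nat} states that
\[
|3A|\geq3|A+H|-2|H|.
\]
If $A\subseteq H$, then $3A=H$ is the subgroup generated by a divisor $g$ of $q$, and $g$ divides every element of $S$. As $N\leq n-2$, we get
\[
\nu(F)\geq\left\lfloor\frac{n-2}g\right\rfloor\geq|S|.
\]
Otherwise $|A+H|\geq2|H|$, so that $|3A|\geq2|A|$. As $q\leq n-2$, we get
\[
\nu(F)\geq2|A|\left\lfloor\frac{n-2}q\right\rf loor
\geq|A|\left\lceil\frac Nq\right\rceil\geq|S|.\qedhere
\]
\end{proof}

\subsection{Generators}
To pass from the nullcone to the generators, we use the Brian\c con--Skoda theorem \cite{BS,LS}: for an ideal $\mathfrak a$ of a polynomial ring in $r$ variables, the integral closure of $\mathfrak a^r$ is contained in $\mathfrak a$. Degree arguments of the following type are familiar in the theory of integral and tight closure.

\begin{lemma}\label{BS}
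If $V$ has nonconstant invariants, then $\beta(V)\leq\sigma(V)\dim V$.
\end{lemma}

\begin{proof}
Set $r=\dim V$. Let $I_1,\dots,I_k$ be homogeneous invariants which define the nullcone and have positive degrees at most $\sigma(V)$. Let $\mathfrak a$ be the ideal they generate in $\C[V]$, and let $I$ be a homogeneous invariant of degree $L>r\sigma(V)$. By Hilbert's theorem \cite{Hil}, there is a relation
\[
I^d+c_1I^{d-1}+\cdots+c_d=0,
\]
where $c_i\in\C[I_1,\dots,I_k]$ is homogeneous of degree $iL$. Then $c_i\in\mathfrak a^{ir}$, so $I$ is integral over $\mathfrak a^r$, and hence $I\in\mathfrak a$. Averaging over $\SU$, we obtain $I=\sum_jI_jI_j'$, where the $I_j'$ are invariants of degree less than $L$.
\end{proof}

\begin{corollary}\label{generators}
Let $V$ be a direct sum of spaces of binary forms of degrees at most $n$. Then
\[
\sigma(V)\leq Cn\qquad\mbox{and}\qquad\beta(V)\leq Cn\cdot\min\Big(\dim V,\ \sum_{j=0}^n(j+1)^2\Big).
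\]
In particular, the invariants and the covariants of one form of degree $n$ are generated in degree $O(n^2)$. Those of any system of forms of degrees at most $n$ are generated in degree $O(n^4)$.
\end{corollary}

\begin{proof}
Consider a point of $V$ outside the nullcone. If one of its components is not a nullform, Theorem \ref{separate} applies to this component. Otherwise each nonzero component has a unique root whose multiplicity exceeds half its degree. By the Hilbert--Mumford criterion, two of these roots $\ell$ and $\ell'$ are distinct. By Corollary \ref{rect}(2), two quadratic covariants take as values nonzero multiples of $\ell^{2a}$ and $\ell'^{\,2b}$, where $1\leq a,b\leq n$. Raise them to the powers $b$ and $a$, and take the transvectant of index $2ab$. This is an invariant of degree $2a+2b\leq4n$, and its value is a nonzero multiple of $[\ell,\ell']^{2ab}$. So $\sigma(V)\leq Cn$.

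Lemma \ref{BS} now gives $\beta(V)\leq Cn\dim V$. By Weyl's polarization theorem \cite{Weyl}, $\beta(V)$ does not change if we keep at most $j+1$ copies of each $V_j$. This gives the second bound. Finally, the covariants of $V$ are the invariants of $V\oplus V_1$.
\end{proof}

\section{Conclusion and perspectives}

For binary forms of degree $n$, the degrees needed to define the nullcone, to separate the closed orbits and to form a system of parameters all have order exactly $n$. Two questions remain open.

The first is whether the shift $M$ in Theorem \ref{hsop} can be removed, which would give Dixmier's conjecture. The obstruction coming from forms with symmetries causes no difficulty, since Lemma \ref{symmetric} holds for $M=0$. On the other hand, Example \ref{lower} shows that the largest degree in (\ref{Dixmier}) cannot be lowered. A proof would therefore need exact versions of Propositions \ref{stable} and \ref{theta}.

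The second is the growth of $\beta(V_n)$, which now lies between $n-1$ and $Cn(n+1)$. The upper bound loses a factor $\dim V_n$ in Lemma \ref{BS}, and we do not know whether the generators can also be chosen in degree $O(n)$.

\end{document}
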